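# Almost Lipschitz recovery of the metric and the potential from the Schrödinger Dirichlet-to-Neumann map on non-trapping manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Dirichlet-to-Neumann map of the dynamical Schrödinger equation, on any time interval, determines a non-trapping metric and a potential up to a diffeomorphism, with conditional Hölder stability of every exponent $\theta<1$. We make no assumption on conjugate points, convexity or the geodesic X-ray transform. The two metrics need not be close or conformal. The same result holds for the wave equation.

## 1. Results

Let $M$ be a compact connected smooth manifold of dimension $n\ge2$ with nonempty boundary. A *pair* $(g,q)$ consists of a smooth metric and a smooth real function on $M$. Let $f$ be smooth on $[0,T]\times\partial M$ and vanish to infinite order at $t=0$. Solve
$$(i\partial_t+\Delta_g+q)u=0,\qquad u|_{t=0}=0,\qquad u|_{(0,T)\times\partial M}=f,$$
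and set $\Lambda_{g,q}f=\partial_\nu u$. For two pairs put
$$\varepsilon=\sup_f\frac{\|(\Lambda_{g,q}-\Lambda_{g',q'})f\|_{L^2((0,T)\times\partial M)}}{\|f\|_{H^1((0,T)\times\partial M)}} .$$
Norms refer to a fixed reference metric. The number $\varepsilon$ is bounded by the operator norm used in [BD].

We call $g$ *non-trapping* if it has a smooth extension to the double of $M$ for which every geodesic starting in $M$ leaves $M$. This is an open condition. For a strictly convex boundary it is the usual notion, so it holds for all simple metrics.

**Theorem 1.** Let $\mathcal K,\mathcal K'$ be sets of pairs that are compact in the $C^\infty$ topology, and suppose that the metrics in $\mathcal K$ are non-trapping. Let $T>0$, $m\in\mathbb N$ and $0<\theta<1$. There is $C$ such that the following holds for all $(g,q)\in\mathcal K$ and $(g',q')\in\mathcal K'$.

(a) There is a diffeomorphism $\Psi$ of $M$ with $\Psi|_{\partial M}=\mathrm{Id}$ and
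$$\|\Psi^*g'-g\|_{C^m(M)}+\|\Psi^*q'-q\|_{C^m(M)}\le C\varepsilon^\theta. \tag{1.1}$$

(b) If $g'$ is conformal to $g$, in particular if $g'=g$, then (1.1) holds with $\Psi=\mathrm{Id}$.

Locally, bounds on finitely many derivatives suffice.

**Corollary 2.** Let $(g_0,q_0)$ be a pair with $g_0$ non-trapping, and let $T,m,\theta$ be as above. There are $K,\delta,C$ such that (a) and (b) hold for any two pairs within distance $\delta$ of $(g_0,q_0)$ in $C^K$.

*Proof.* Otherwise choose counterexamples with $K=C=j$ and $\delta=1/j$. They converge to $(g_0,q_0)$ in $C^\infty$. A tail of this sequence, together with its limit, is a compact set that contradicts Theorem 1. ∎

By interpolation, closeness in $C^K$ follows from a $C^{K+1}$ bound and sufficient closeness in $C^0$.

**Theorem 3.** Theorem 1 also holds for the Dirichlet-to-Neumann map of $\partial_t^2-\Delta_g-q$, provided $T$ is large enough in terms of $\mathcal K,\mathcal K',m,\theta$.

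### Previous results

*Schrödinger equation.* Bellassoued and Dos Santos Ferreira [BD] work with a known simple metric. They prove Hölder stability for the potential, with exponent $1/8$. Separately, they prove it for a conformal factor that is close to $1$ and equal to $1$ near $\partial M$. Magnetic and time-dependent potentials on simple manifolds are treated in [Be, KT]. Arnaiz and Guillarmou [AG] extend both results of [BD] to manifolds with strictly convex boundary, hyperbolic trapped set and no conjugate points. They note that stability for non-simple metrics is open in general.

*Wave equation.* Stefanov–Uhlmann [SU1] and Montalto [Mo] recover the full metric with Hölder stability near a simple metric whose X-ray transform on 2-tensors is solenoidally injective. Conformal factors of non-simple metrics are treated under conditions on the caustics [BZ] or under a convex foliation condition [SUV]. For potentials with a known metric, Bao and Yun [BY] obtain exponents near $1$ in the Euclidean case. Filippas and Oksanen [FO] obtain a Lipschitz estimate under a null-cone foliation condition. On general manifolds uniqueness is known [BK, KKL], but the known stability is doubly logarithmic [BILL].

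### What is new

Corollary 2 contains the conformal-factor theorem of [BD]. To my knowledge, Theorems 1 and 3 are the first Hölder estimates valid on all non-trapping manifolds, even for the potential alone. For the full metric they also improve the known results on simple manifolds: no genericity, closeness or agreement at the boundary is required, and $\theta$ is arbitrarily close to $1$. They cover non-trapping surfaces with conjugate points, where the X-ray transform itself is unstable [MSU, KRS].

We need more a priori smoothness than the $W^{1,\infty}$ bound on potentials in [BD, AG]. We do not treat the trapped geometries of [AG].

### Method

We use reflected waves in place of the X-ray transform. Two wave packets that collide head-on detect a perturbation at twice their frequency. They may collide again elsewhere, but we arrange that no other collision is head-on. The other collisions therefore see *strictly lower* frequencies. This triangular structure gives an estimate in a negative Sobolev space.

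Linearization by reflected waves is classical in seismic imaging [Bey], where repeated collisions are a known obstruction [St]. Our injectivity argument adapts ideas of the boundary control method [BK, KKL, OYY]. The passage from a linear estimate with loss of derivatives to a nonlinear Hölder estimate follows the scheme of [SU2].

## 2. The linearized problem

In Sections 2–6, $N$ is a closed connected manifold and $O\subset N$ is open and connected. We fix a sequence of metrics and real potentials $(g_j,V_j)\to(g_\infty,V_\infty)$ in $C^\infty(N)$. We assume that every geodesic of $g_\infty$ meets $O$. By compactness, there is an open set $\omega\Subset O$ that every such geodesic meets.

We drop the index $j$. All constants are uniform for large $j$. Write
$$H=-\Delta_g+V,\qquad U_t=e^{-itH},\qquad \|\cdot\|_r=\|\cdot\|_{H^r(N)}.$$
Fix $\chi\in C_0^\infty(O)$ equal to $1$ on $\omega$, and a real $\chi_0\in C_0^\infty(\omega)$ equal to $1$ on some ball.

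A *perturbation* $Q=(A,W)$ consists of a real symmetric 2-tensor and a real function, both distributions. It acts by $Qu=-\operatorname{div}(A\nabla u)+Wu$ and has the form
$$Q(u,v)=\langle A,du\odot d\bar v\rangle+\langle W,u\bar v\rangle,$$
where $\odot$ is the symmetrized product. Its *data* are
$$D_tQ(w,w')=\int_0^tQ(U_\tau w,U_{\tau-t}w')\,d\tau,\qquad w,w'\in C_0^\infty(\omega).$$
Let $\|DQ\|$ be the supremum of $|D_tQ(w,w')|$ over $|t|\le T$ and $\|w\|_4,\|w'\|_4\le1$.

**Infinitesimal diffeomorphisms.** For a real vector field $Y$ put
$$(LY)_{ik}=\nabla_iY_k+\nabla_kY_i,\qquad K_Y=Y+\tfrac12\operatorname{div}Y .$$
The operator $K_Y$ is antisymmetric, so $[H,K_Y]$ is real, symmetric and of order two. Computing its principal part and its value on the function $1$ gives
$$Q_Y:=[H,K_Y]=\big(LY,\ -\tfrac12\Delta\operatorname{div}Y-YV\big). \tag{2.1}$$
Differentiating $(K_YU_\tau w,U_{\tau-t}w')$ in $\tau$ gives
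$$D_tQ_Y(w,w')=i(K_Yw,U_{-t}w')-i(K_YU_tw,w'). \tag{2.2}$$
Both formulas extend to distributions $Y$. The right side of (2.2) depends only on $Y|_\omega$.

By the Ricci identity, $\nabla^2Y$ is a linear combination of components of $\nabla LY$ and of curvature terms applied to $Y$. Hence $J=(Y,\nabla Y)$ satisfies, in coordinates,
$$\partial_iJ=B_iJ+F_i, \tag{2.3}$$
where the $B_i$ are smooth matrices and the $F_i$ are linear in $\nabla LY$. In particular, a Killing field that vanishes on an open set is zero.

**A gauge.** Let $P=\chi_0e^{-\nabla^*\nabla}\chi_0$ act on vector fields, with the heat operator taken for $g_\infty$. This operator is smoothing. For $g=g_\infty$,
$$(L^*L+P)Z=0\quad\Longrightarrow\quad Z=0. \tag{2.4}$$
Indeed, $Z$ is smooth by ellipticity, and pairing with $Z$ gives $LZ=0$ and $\chi_0Z=0$. Thus $L^*L+P:H^1\to H^{-1}$ is invertible for $g_\infty$, and uniformly so for large $j$.

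For $Q\in L^2\times H^{-2}$ define
$$Y=(L^*L+P)^{-1}L^*A,\qquad \tilde Q=(\tilde A,\tilde W)=Q-Q_Y .$$
Then $\tilde Q\in H^{-2}$ and
$$L^*\tilde A=PY. \tag{2.5}$$

**Theorem 4.** There are $\sigma$ and $C$ such that, for all large $j$ and all $Q\in L^2\times H^{-2}$ vanishing on $O$,
$$\|\tilde Q\|_{-\sigma}+\|\chi_0Y\|_{-\sigma}\le C\|DQ\|.$$

Through Section 4, $Q$ is as in this theorem. We first record a Korn-type inequality.

**Lemma 5.** For all real $r,\ell$, we have $\|\chi Y\|_r\lesssim\|\tilde A\|_{r+1}+\|\chi_0Y\|_{-\ell}$.

*Proof.* On $O$ we have $LY=-\tilde A$. In a coordinate ball $B\Subset O$, integrating (2.3) along segments gives
$$J(x)=G(x,z,1)J(x+z)-\int_0^1G(x,z,\tau)\,z^iF_i(x+\tau z)\,d\tau,$$
with smooth matrices $G$. Multiply by $\varphi_1(x)\varphi_2(x+z)$, where $\varphi_1,\varphi_2\in C_0^\infty(B)$ and $\int\varphi_2=1$, and integrate in $z$. The resulting identity extends to distributions.

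The first term is a smoothing operator applied to $\varphi_2J$. The second is an average of translates of $F$ multiplied by smooth cutoffs, so its $H^r$ norm is $\lesssim\|\tilde A\|_{r+1}$. Hence
$$\|\varphi_1J\|_r\lesssim\|\tilde A\|_{r+1}+\|\varphi_2J\|_{-\ell'}\quad\text{for every }\ell'.$$
Since $O$ is connected, finitely many chains of such balls, starting where $\chi_0=1$, cover $\operatorname{supp}\chi$. ∎

## 3. Wave packets

Let $0<h\le1$. A family of functions is *negligible* if it is $O(h^\infty)$ in every $C^m$ norm. A *packet at* $(x,\xi)\in T^*N$ is a family which, up to a negligible one, has the coordinate form
$$\beta(y-x)\,e^{i\xi\cdot(y-x)/h}\,a\big((y-x)/\sqrt h\big).$$
Here $\beta$ is a cutoff equal to $1$ near $0$, the covector $\xi$ is bounded, and the *profile* $a$ ranges in a bounded subset of the Schwartz space $\mathcal S$. All of $x,\xi,a$ may depend on $h$, and $a$ may be vector valued. We write $\psi[x,\xi,a]$ for this expression in normal coordinates at $x$.

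By Taylor's formula, the notion does not depend on the coordinates. A packet $\psi$ satisfies $h\,d\psi=i\xi\psi+\sqrt h\,\psi'$, where $\psi'$ is a packet at the same point.

Let $\psi_1,\psi_2$ be packets at $(x_1,\xi_1)$ and $(x_2,\xi_2)$, and put $d=d(x_1,x_2)$. If $d$ is bounded below, then $\psi_1\bar\psi_2$ is negligible. If $d$ is small, then, in a common chart,
$$\psi_1\bar\psi_2=(1+d^2/h)^{-1}\times\big(\text{a packet at }(x_1,\xi_1-\xi_2)\big). \tag{3.1}$$
This holds because $a_1(\cdot)\,\bar a_2(\cdot+z)$ decays rapidly in $\mathcal S$ as $|z|\to\infty$.

Let $\Phi_s$ be the Hamiltonian flow of $|\xi|_g^2$. The next lemma is the standard propagation of coherent states [CR].

**Lemma 6.** For bounded $s$, the function $U_{hs}\psi[x,\xi,a]$ is a packet at $\Phi_s(x,\xi)$. For small $|s|$ it equals, in normal coordinates at $x$ and up to a negligible term,
$$e^{i(\xi\cdot y-s|\xi|^2)/h}\,a_{s,h}\big((y-2s\xi)/\sqrt h\big),\qquad a_{s,h}=a+O(|s|+\sqrt h)\ \text{ in }\mathcal S. \tag{3.2}$$
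Each bound is controlled linearly by a Schwartz seminorm of $a$.

*Proof.* Work on successive intervals on which the trajectory $(x(s),\xi(s))$ stays in one chart. Insert
$$e^{i(s|\xi|^2+\xi(s)\cdot(y-x(s)))/h}\,a\big(s,(y-x(s))/\sqrt h\big)$$
into $ih\partial_su=h^2Hu$, and expand the coefficients at $x(s)$. The terms of order $1$ and $\sqrt h$ cancel by Hamilton's equations. What remains is
$$i\partial_sa=(\mathcal P_0+\sqrt h\,\mathcal P_1+\cdots)a,$$
where the $\mathcal P_k$ are differential operators with polynomial coefficients.

The operator $\mathcal P_0$ is the Weyl quantization of a real quadratic form plus a constant, so its propagator preserves $\mathcal S$. We can therefore solve to any order in $\sqrt h$. The remainder is controlled by Duhamel's formula, since $U_t$ is uniformly bounded on each Sobolev space. In normal coordinates $x(s)=2s\xi$ and $\xi(s)=\xi$, which gives (3.2). ∎

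We measure $\tilde Q_h:=(\tilde A,h^2\tilde W)$ by testing it against Gaussians. Fix a finite atlas and a subordinate partition of unity $\vartheta_\alpha$. Let $N_\alpha$ be a compact neighbourhood of $\operatorname{supp}\vartheta_\alpha$ in its chart. Put
$$G_{x,\zeta,h}(y)=e^{i\zeta\cdot(y-x)/h-|y-x|^2/h},\qquad b(h)=\max_\alpha\ \sup_{x\in N_\alpha,\ |\zeta|_{g(x)}\le1}\big|\langle\vartheta_\alpha\tilde Q_h,G_{x,\zeta,h}\rangle\big|.$$
The pairing is taken componentwise. For $\ell\ge0$ we have
$$b(h)\le C_\ell h^{-\ell}\|\tilde Q\|_{-\ell}. \tag{3.3}$$

In the rest of this section and in Section 4, **constants written $C$ do not depend on $\ell$**, while constants written $C_\ell$ may.

**Lemma 7.** (a) Let $0<r_0<r$ and $h\le\min(r,1)$. If $\psi$ is a packet at $(x,\zeta)$ with $|\zeta|\le r_0$, then
$$|\langle\tilde Q_h,\psi\rangle|\le C\,b(h/r)+C_\ell\|\tilde Q\|_{-\ell}.$$

(b) For $\sigma_0\ge0$,
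$$\|\tilde Q\|_{-\sigma_0-n-3}\le C_{\sigma_0,\ell}\Big(\sup_{h\le1}h^{\sigma_0}b(h)+\|\tilde Q\|_{-\ell}\Big).$$

*Proof.* (a) With respect to $h'=h/r$, the function $\psi$ is a packet at $(x,\zeta/r)$, and $|\zeta/r|\le r_0/r<1$. If $x$ is away from $\operatorname{supp}\vartheta_\alpha$, then $\vartheta_\alpha\psi$ is negligible. Otherwise, apply the inversion formula for the Gaussian windowed Fourier transform to the profile. Up to a negligible term, this gives
$$\psi=\iint c(z,\eta)\,G_{x+\sqrt{h'}z,\ \zeta/r+\sqrt{h'}\eta,\ h'}\,dz\,d\eta$$
in the chart, with $|c|$ rapidly decreasing, uniformly in all parameters.

For a small constant $c_0$, the Gaussians with $|z|+|\eta|\le c_0h^{-1/2}$ are among those defining $b(h')$. They contribute at most $Cb(h')$. The others contribute $O(h^\infty)\|\tilde Q\|_{-\ell}$.

(b) We have
$$e^{i\eta\cdot y}=(\pi h)^{-n/2}\int e^{i\eta\cdot x}G_{x,h\eta,h}(y)\,dx .$$
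Take $h=c_0/\langle\eta\rangle$ with $c_0$ small. The points $x\notin N_\alpha$ contribute a negligible function on $\operatorname{supp}\vartheta_\alpha$. Hence
$$|\langle\vartheta_\alpha\tilde Q,e^{i\eta\cdot y}\rangle|\le Ch^{-n/2-2}\big(b(h)+C_\ell\|\tilde Q\|_{-\ell}\big).$$
Square this, multiply by $\langle\eta\rangle^{-2(\sigma_0+n+3)}$ and integrate. ∎

## 4. The backscattering estimate

For $\frac12\le|\zeta|\le1$ and $\mu\perp\zeta$ in $T_x^*N$, set
$$\xi_1=\mu+\zeta/2,\qquad \xi_2=\mu-\zeta/2 .$$
Then $|\xi_1|=|\xi_2|$ and $\xi_1-\xi_2=\zeta$. Write
$$(x_i(s),\xi_i(s))=\Phi_s(x,\xi_i),\qquad d(s)=d(x_1(s),x_2(s)).$$
When $d(s)$ is small, we compare covectors in normal coordinates at $x_1(s)$.

**Lemma 8.** There are $\delta,c>0$, $r_0\in[\frac12,1)$ and a compact set $\omega_0\subset\omega$ with the following property. For each $(x,\zeta)$ there are numbers $s_0,s_1$, taken from a fixed finite set, such that $0<s_1<|s_0|$, formula (3.2) applies for $|s|\le s_1$, and for all $|\mu|\le\delta$:

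1. $x_1(-s_0),\,x_2(s_0)\in\omega_0$ and $d(\pm s_0)\ge c$;
2. if $s_1\le|s|\le|s_0|$ and $d(s)\le c$, then $|\xi_1(s)-\xi_2(s)|\le r_0$;
3. $\int_{|s|\le|s_0|}(1+d(s)^2/h)^{-1}ds\le C\sqrt h$.

*Proof.* First take $g=g_\infty$, fix $(x,\zeta)$ and let $\mu=0$. Then $x_2(s)=x_1(-s)$ and $\xi_2(s)=-\xi_1(-s)$.

Call $s$ a *collision* if $d(s)=0$. Since $\Phi_s$ is injective, the two velocities at a collision are different. In particular, collisions are isolated.

The set $\{s:x_1(-s)\in\omega\}$ is open and nonempty. Choose $s_0$ in it that is not a collision. If the orbit of $(x,\xi_1)$ is periodic with least period $p$, this set is $p$-periodic, so we can also require $|s_0|<p/2$. Then (1) holds, and
$$\Phi_s(x,\xi_1)\ne\Phi_{-s}(x,\xi_1)\qquad\text{for }0<|s|\le|s_0|.$$
At a collision in this range, $\xi_1(s)$ and $\xi_1(-s)$ are therefore distinct covectors at the same point, both of length $|\zeta|/2$. Hence
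$$|\xi_1(s)-\xi_2(s)|=|\xi_1(s)+\xi_1(-s)|<|\zeta|\le1 .$$

Fix a small $s_1$. By compactness in $s$, properties (1) and (2) hold, for suitable $c,r_0,\omega_0$, for all nearby $(g,x,\zeta,\mu)$.

After decreasing $c$ and this neighbourhood, the relative velocity is bounded below wherever $d(s)\le c$. That set of times is then covered by a bounded number of intervals, on each of which some coordinate of $x_1(s)-x_2(s)$ has derivative bounded away from zero. This gives (3).

Finally, cover the compact set of all $(x,\zeta)$ by finitely many of these neighbourhoods. ∎

**Proposition 9.** There is $\sigma$ such that, for every $\ell\ge0$,
$$\|\tilde Q\|_{-\sigma}\le C_\ell E_\ell,\qquad E_\ell:=\|DQ\|+\|\tilde Q\|_{-\ell}+\|\chi Y\|_{-\ell}.$$

*Proof.* Fix $r\in(r_0,1)$. Let $\mathcal R$ denote any quantity bounded in absolute value by
$$Cb(h/r)+C\sqrt h\,b(h/2)+C_\ell h^{-10}E_\ell .$$
We show that $b(h)=\mathcal R$ for small $h$.

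*Step 1: the data.* Take $(x,\zeta,\mu)$ as in Lemma 8 and $a_1,a_2\in\mathcal S$. Put
$$u_i(s)=U_{hs}\psi[x,\xi_i,a_i],\qquad \Theta(s)=\big(h^2du_1\odot d\bar u_2,\ u_1\bar u_2\big).$$
Let $\chi_1\in C_0^\infty(\omega)$ equal $1$ near $\omega_0$, and set
$$w=\chi_1u_1(-s_0),\qquad w'=\chi_1u_2(s_0),\qquad t=2hs_0 .$$
For small $h$ we have $|t|\le T$. By Lemma 8(1), the cutoff changes these functions negligibly. Substituting $\tau=h(s+s_0)$ gives
$$hD_t\tilde Q(w,w')=\int_{-s_0}^{s_0}\langle\tilde Q_h,\Theta(s)\rangle\,ds+O(h^\infty)\|\tilde Q\|_{-\ell}.$$
Since $\|w\|_4,\|w'\|_4\le Ch^{-4}$, we have
$$|D_tQ(w,w')|\le C_\ell h^{-10}E_\ell . \tag{4.1}$$
Each term of (2.2) pairs $\chi Y$ with products of packets whose centres are at distance $d(\pm s_0)\ge c$. So $D_tQ_Y(w,w')=O(h^\infty)\|\chi Y\|_{-\ell}$. Therefore
$$h^{-1/2}\int_{|s|\le|s_0|}\langle\tilde Q_h,\Theta(s)\rangle\,ds=\mathcal R. \tag{4.2}$$

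*Step 2: the other collisions.* Let $s_1\le|s|\le|s_0|$. By (3.1), Lemma 8(2) and Lemma 7(a),
$$|\langle\tilde Q_h,\Theta(s)\rangle|\le(1+d(s)^2/h)^{-1}\big(Cb(h/r)+C_\ell\|\tilde Q\|_{-\ell}\big).$$
By Lemma 8(3), these times contribute $\mathcal R$ to (4.2).

*Step 3: the collision at $s=0$.* For $|s|\le s_1$ use (3.2) and put $s=\sqrt h\,S$. The time-dependent phases cancel because $|\xi_1|=|\xi_2|$. Since $|\xi_1-\xi_2|\ge\frac12$, the function
$$z\mapsto a_1(z-2S\xi_1)\,\bar a_2(z-2S\xi_2)$$
decays rapidly in $\mathcal S$ as $|S|\to\infty$. Denote its integral over $S\in\mathbb R$ by $a_1\star a_2$. The profile errors in (3.2) are $O(\sqrt h\langle S\rangle)$, so
$$h^{-1/2}\int_{|s|\le s_1}\Theta(s)\,ds=(\xi_1\odot\xi_2,1)\,\psi[x,\zeta,a_1\star a_2]+\sqrt h\,\psi',$$
where $\psi'$ is a packet at $(x,\zeta)$. Apply Lemma 7(a), with radii $1$ and $2$, to $\psi'$. For $\varphi=a_1\star a_2$ we obtain
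$$\big\langle\tilde Q_h,\ (\mu\odot\mu-\tfrac14\zeta\odot\zeta,\ 1)\,\psi[x,\zeta,\varphi]\big\rangle=\mathcal R. \tag{4.3}$$
Each constant here is bounded by a product of Schwartz seminorms of $a_1$ and $a_2$.

*Step 4: arbitrary profiles.* Given $\varphi\in\mathcal S(\mathbb R^n)$, define $F\in\mathcal S(\mathbb R^{2n})$ by
$$F(z_1,z_2)=\frac{2|\zeta|}{\sqrt\pi}\,\varphi\Big(z_1+\frac{\zeta\cdot(z_2-z_1)}{|\zeta|^2}\,\xi_1\Big)e^{-|z_2-z_1|^2}.$$
Then $\int F(z-2S\xi_1,z-2S\xi_2)\,dS=\varphi(z)$.

Expand $F$ in tensor products of Hermite functions. The coefficients decay rapidly, while each seminorm of the Hermite functions grows polynomially. Summing (4.3) over this expansion proves (4.3) for all $\varphi$, uniformly on bounded subsets of $\mathcal S$.

*Step 5: all tensor components.* Let $\psi=\psi[x,\zeta,\varphi]$, and let $e$ be a constant unit vector in the normal coordinates. Then
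$$hL(\psi e)=2i(\zeta\odot e)\psi+\sqrt h\,\psi',$$
with $\psi'$ a packet at $(x,\zeta)$. By (2.5), and because $P$ is smoothing,
$$|\langle\tilde A,L(\psi e)\rangle|=|\langle PY,\psi e\rangle|\le C_\ell E_\ell .$$
Hence
$$\langle\tilde Q_h,(\zeta\odot e,0)\psi\rangle=\mathcal R. \tag{4.4}$$

Let $(e_i)$ be an orthonormal basis of $\zeta^\perp$. Use (4.3) with $\mu=0$ and with $\mu=\delta(e_i+e_k)/2$ for all $i,k$. The differences span the symmetric tensors over $\zeta^\perp$. Equation (4.4) supplies the remaining symmetric tensors, and then $\mu=0$ gives the scalar component.

Thus $\langle\tilde Q_h,\psi\rangle=\mathcal R$ for every vector-valued packet $\psi$ at a point with $\frac12\le|\zeta|\le1$. For $|\zeta|\le\frac12$ the same follows from Lemma 7(a). The functions $\vartheta_\alpha G_{x,\zeta,h}$ are packets, so
$$b(h)\le Cb(h/r)+C\sqrt h\,b(h/2)+C_\ell h^{-10}E_\ell \tag{4.5}$$
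for small $h$.

*Step 6: absorption.* With $C$ from (4.5), choose $\sigma_0\ge10$ so that $Cr^{\sigma_0}\le\frac14$. This choice does not depend on $\ell$. Put $b_*=\sup_{h\le1}h^{\sigma_0}b(h)$, which is finite by (3.3) with $\ell=2$.

Choose $h_0$ small enough that (4.5) holds for $h\le h_0$ and that $C2^{\sigma_0}\sqrt{h_0}\le\frac14$. For $h\le h_0$, (4.5) gives
$$h^{\sigma_0}b(h)\le\tfrac12b_*+C_\ell E_\ell .$$
For $h\ge h_0$ the same bound follows from (3.3). Hence $b_*\le C_\ell E_\ell$, and Lemma 7(b) completes the proof. ∎

## 5. The kernel of the linearization

In this section $(g,V)=(g_\infty,V_\infty)$. We use Tataru's unique continuation theorem in its global form ([Ta], [KKL, Chapters 2–3]):

> If a smooth solution of $(\partial_t^2+H)u=0$ vanishes on $(-\tau,\tau)\times B$, with $B$ open, then $u(0,x)=0$ whenever $d(x,B)<\tau$.

The theorem extends to solutions that are continuous in $t$ with values in $\mathcal D'(N)$, because mollifying in $t$ makes them smooth.

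**Proposition 10.** Let $Q$ be any perturbation with $D_tQ=0$ for $|t|\le T$. Then $Q=Q_X$ for a distributional vector field $X$ that vanishes on $\omega$.

*Proof.* We construct an operator $K$ with $[H,K]=Q$ and show that it has the form $K_X$.

*Step 1: resolvents.* Expand $w,w'$ in eigenfunctions of $H$. Their coefficients decay rapidly and $H$ is bounded below. So $D_tQ(w,w')$ is holomorphic for $\operatorname{Im}t<0$ and continuous up to the real axis. It vanishes on an interval, hence for all $t$. Taking the Laplace transform gives, with $R(z)=(H-z)^{-1}$,
$$R(z)QR(z)w=0\ \text{ on }\omega,\qquad w\in C_0^\infty(\omega),\quad z\notin\operatorname{spec}H. \tag{5.1}$$

*Step 2: definition of $K$.* Let $\lambda$ be an eigenvalue with eigenspace $\mathcal E_\lambda$ and projection $\Pi$. Write
$$R(z)=\frac{\Pi}{\lambda-z}+S+O(\lambda-z).$$
By elliptic unique continuation, restriction to $\omega$ is injective on $\mathcal E_\lambda$. Equivalently, $\Pi C_0^\infty(\omega)=\mathcal E_\lambda$.

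The double pole in (5.1) therefore gives $\Pi Q\Pi=0$. The simple pole gives
$$SQ\Pi w+\Pi QSw=0\quad\text{on }\omega .$$
Thus $\Pi QSw$ depends only on $\Pi w$. Write it as $B_\lambda\Pi w$, with a real operator $B_\lambda$ on $\mathcal E_\lambda$. Define $K=SQ+B_\lambda$ on $\mathcal E_\lambda$. Then
$$K\phi=0\ \text{ on }\omega,\qquad (H-\lambda)K\phi=Q\phi\qquad(\phi\in\mathcal E_\lambda). \tag{5.2}$$

The operator $K$ is antisymmetric. For $\phi'\in\mathcal E_{\lambda'}$ with $\lambda'\neq\lambda$, this follows from $(K\phi,\phi')=Q(\phi,\phi')/(\lambda'-\lambda)$. Within one eigenspace it follows from
$$(B_\lambda\Pi w,\phi)=(w,SQ\phi)=-(w,B_\lambda\phi)=-(\Pi w,B_\lambda\phi).$$

*Step 3: continuity.* Choose a real $\chi_2\in C_0^\infty(\omega)$ such that every geodesic meets $\{\chi_2\ne0\}$. For large $\lambda$,
$$\|f\|_0\lesssim\|(H-\lambda)f\|_0+\|\chi_2f\|_0. \tag{5.3}$$
Indeed, a normalized sequence of counterexamples would have a semiclassical measure that is a flow-invariant probability measure on $S^*N$ and vanishes over $\{\chi_2\neq0\}$ [Z, Chapter 5]. No such measure exists.

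Let $\phi\in\mathcal E_\lambda$ be normalized. For a fixed large $\ell$, the number $\rho=\|Q\phi\|_{-\ell}$ is polynomially bounded in $\lambda$. Split $K\phi=f_1+f_2$, where $f_1$ is the spectral projection onto $[\lambda-1,\lambda+1]$. By (5.2),
$$\|f_2\|_{-\ell}\lesssim\rho,\qquad\|(H-\lambda)f_1\|_0\lesssim\lambda^{\ell/2}\rho,$$
$$\|\chi_2f_1\|_0^2=-(f_2,\chi_2^2f_1)\lesssim\lambda^{\ell/2}\rho\,\|f_1\|_0 .$$
Now (5.3) gives $\|f_1\|_0\lesssim\lambda^{\ell/2}\rho$. So $\|K\phi\|_{-\ell}$ is polynomially bounded, and $K$ extends continuously to a map $C^\infty(N)\to\mathcal D'(N)$. It is real and antisymmetric, it satisfies $[H,K]=Q$, and $Kf=0$ on $\omega$ for every $f$.

*Step 4: $K$ is local.* Let $x\ne y$. There is $z\in\omega$ with $d(x,z)\ne d(y,z)$. Otherwise the two distance functions would have the same value and gradient at a point of $\omega$ outside $\{x,y\}$ and both cut loci, which forces $x=y$.

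By antisymmetry of the kernel of $K$, we may assume $d(x,z)<\tau<d(y,z)$. Take a small ball $B\subset\omega$ around $z$. Let $f$ be smooth and supported so close to $y$ that $d(\operatorname{supp}f,B)>\tau$. Put
$$u(t)=\cos(t\sqrt H)f,\qquad v(t)=\cos(t\sqrt H)Kf .$$
Then $Ku-v$ has zero Cauchy data, and $(\partial_t^2+H)(Ku-v)=Qu$. The source is supported where $d(\cdot,\operatorname{supp}f)\le|t|$. By finite speed of propagation, so is $Ku-v$.

Hence $v=Ku=0$ on $(-\tau,\tau)\times B$. Tataru's theorem gives $Kf=0$ near $x$. So the kernel of $K$ is supported on the diagonal. Therefore $K$ is a differential operator of finite order with distributional coefficients [H, Theorem 5.2.3].

*Step 5: the order of $K$.* Suppose $K$ has order at least two, with principal symbol $\kappa\neq0$. Since $[H,K]$ has order at most two, $\{|\xi|^2,\kappa\}=0$. So $\kappa$ is invariant under the geodesic flow. It vanishes over $\omega$, which every geodesic meets. Hence $\kappa=0$, a contradiction.

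Thus $K$ has order at most one. Being real and antisymmetric, it equals $K_X$ for some $X$, and $X=0$ on $\omega$. ∎

## 6. Proof of Theorem 4

Proposition 9 with $\ell=\sigma+3$, combined with Lemma 5, gives
$$\|\tilde Q\|_{-\sigma}+\|\chi Y\|_{-\sigma-1}\lesssim\|DQ\|+\|\tilde Q\|_{-\sigma-2}+\|\chi_0Y\|_{-\sigma-2}. \tag{6.1}$$
We claim that the last two terms can be dropped for large $j$.

If not, there are perturbations, along a subsequence $j\to\infty$, for which the left side equals $1$ and $\|DQ\|\to0$. Pass to weak limits $\tilde Q\rightharpoonup\tilde Q_\infty$ and $\chi Y\rightharpoonup Y_\infty$. By Rellich's theorem and (6.1), $(\tilde Q_\infty,\chi_0Y_\infty)\ne0$.

By (2.2), the perturbation
$$Q^\sharp:=\tilde Q+Q_{\chi Y}=Q-Q_{(1-\chi)Y} \tag{6.2}$$
has the same data as $Q$. For smooth $w$, the functions $U_tw$ converge in $C^\infty$ as $j\to\infty$, uniformly for $|t|\le T$. So $\tilde Q_\infty+Q_{Y_\infty}$ has zero data for $(g_\infty,V_\infty)$. By Proposition 10 it equals $Q_X$, with $X=0$ on $\omega$.

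Put $Z=Y_\infty-X$. Then $\tilde Q_\infty=-Q_Z$ and $\chi_0Z=\chi_0Y_\infty$. The limit of (2.5) reads $-L^*LZ=PZ$, so $Z=0$ by (2.4). This contradicts $(\tilde Q_\infty,\chi_0Y_\infty)\ne0$. Theorem 4 follows, with $\sigma+1$ in place of $\sigma$. ∎

## 7. Proof of Theorem 1

Write $V=-q$ and $H=-\Delta_g+V$, and use primes for the second pair. We use the following standard estimate (see [BD, Section 3]). If $(i\partial_t-H)z=F$ on $M$, with zero initial and Dirichlet data and $F(0)=0$, then
$$\sup_t\big(\|\partial_tz\|_{L^2}+\|z\|_{H^2}\big)\lesssim\|F\|_{C^1([0,T];L^2)}. \tag{7.1}$$
In particular, for fixed $f$, the function $\Lambda_{g,q}f\in L^2$ depends continuously on $(g,q)\in C^\infty$.

### 7.1. The boundary metric and uniqueness

First,
$$\|(g-g')|_{T\partial M}\|_{C^0}\lesssim\varepsilon. \tag{7.2}$$
To see this, take $f=\varphi(t)a(x)e^{i\lambda\eta\cdot x}$ in a boundary chart, with $\varphi\in C_0^\infty(0,T)$ and $|\eta|=1$. The harmonic extension of $ae^{i\lambda\eta\cdot x}$ is bounded in $L^2(M)$. By (7.1), $\Lambda_{g,q}f$ differs by $O(1)$ in $L^2$ from the elliptic Dirichlet-to-Neumann map applied to $f$. That map is a pseudodifferential operator with principal symbol $|\eta|_g$, computed in the boundary metric. Hence
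$$\Lambda_{g,q}f=\lambda|\eta|_gf+O(1).$$
Letting $\lambda\to\infty$ gives $\|(|\eta|_g-|\eta|_{g'})a\|_{L^2}\lesssim\varepsilon\|a\|_{L^2}$ for all $a$. This proves (7.2).

Next, suppose $\varepsilon=0$. We show that the pairs differ by a diffeomorphism fixing $\partial M$. Let $(\lambda_k,\phi_k)$ be the Dirichlet eigenvalues and real orthonormal eigenfunctions of $H$. Take $f=\varphi(t)a(x)$ with $\varphi\in C_0^\infty(0,T/2)$. For $t>T/2$,
$$\Lambda_{g,q}f(t)=-i\sum_ke^{-i\lambda_kt}\Big(\int e^{i\lambda_k\tau}\varphi(\tau)\,d\tau\Big)(a,\partial_\nu\phi_k)_{L^2(\partial M)}\,\partial_\nu\phi_k .$$
This series converges absolutely and extends holomorphically to $\operatorname{Im}t<0$. The series for the two pairs agree on $(T/2,T)$, hence for all real $t$, hence frequency by frequency.

The boundary measures agree by (7.2). So the kernels $\sum_{\lambda_k=\lambda}\partial_\nu\phi_k\otimes\partial_\nu\phi_k$ agree for every $\lambda$. Within each eigenspace the $\partial_\nu\phi_k$ are linearly independent. After orthogonal changes of basis, the data $(\lambda_k,\partial_\nu\phi_k)$ of the two pairs therefore coincide. These boundary spectral data determine $(g,q)$ up to a diffeomorphism fixing $\partial M$ ([BK], [KKL, Chapter 3]).

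If the metrics are conformal, this diffeomorphism is conformal and fixes $\partial M$ pointwise. It is then the identity, by [Li] for $n\ge3$ and by the identity theorem for $n=2$.

### 7.2. Reduction to nearby pairs

Suppose that (a) or (b) fails. Choose pairs $(g_j,q_j)\in\mathcal K$ and $(g_j',q_j')\in\mathcal K'$ for which it fails with $C=j$. Then $\varepsilon_j\to0$. Along a subsequence both sequences converge in $C^\infty$, and the limits have the same Dirichlet-to-Neumann map.

By §7.1, after pulling back the second sequence by a fixed diffeomorphism, both converge to the same pair $(g_\infty,q_\infty)\in\mathcal K$. In case (b) no pullback is needed. Pullbacks by diffeomorphisms fixing $\partial M$ do not change $\varepsilon_j$.

In case (a) we also impose the solenoidal gauge, as in [CDS]. For a $C^1$-small vector field $Z$ vanishing on $\partial M$, let $\Psi_Z(x)=\exp_xZ(x)$ in a reference metric. This is a diffeomorphism of $M$ fixing $\partial M$. The map
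$$(Z,g,g')\mapsto\operatorname{div}_g(\Psi_Z^*g')$$
is $C^1$ from $C^{r+2,1/2}\times C^{r+4}\times C^{r+4}$ to $C^{r,1/2}$, and it vanishes at $(0,g_\infty,g_\infty)$. Its derivative in $Z$ there is $\operatorname{div}L$ with Dirichlet conditions. This is an isomorphism by Korn's inequality and Schauder theory.

The implicit function theorem gives zeros $Z_j\to0$. By local uniqueness they tend to $0$ in every $C^r$, and by elliptic regularity they are smooth. After pulling back by $\Psi_{Z_j}$, we may assume in case (a) that
$$\operatorname{div}_{g_j}(g_j'-g_j)=0 .$$

Let $N$ be the double of $M$, and let $O=N\setminus M$, which is connected. Extend $g_\infty$ as in the definition of non-trapping, and extend $V_\infty$ smoothly. Using a continuous extension operator, extend $(g_j,V_j)$ so that they converge in $C^\infty(N)$. We are now in the setting of Section 2.

Drop the index $j$ and put
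$$k=g'-g,\qquad p=V'-V,\qquad d_m=\|(k,p)\|_{C^m(M)} .$$
Every $d_m$ tends to $0$. It suffices to prove $d_m\lesssim\varepsilon^\theta$ for large $j$, since this contradicts the choice of the sequence.

### 7.3. Linearization

Define a perturbation vanishing on $O$ by
$$Q=\big(-1_Mk,\ \ 1_Mp+\tfrac14\Delta(1_M\operatorname{tr}k)\big)\in L^2\times H^{-2}.$$
We claim that
$$\|DQ\|\lesssim e:=\varepsilon+d_1^2. \tag{7.3}$$
Since $\overline{D_tQ(w,w')}=-D_{-t}Q(\bar w,\bar w')$, we may take $0<t\le T$. Let $w,w'\in C_0^\infty(\omega)$ have $H^4$ norm at most $1$, and put
$$u=U_\tau w,\qquad v=U_{\tau-t}w',\qquad f=u|_{\partial M}.$$
On $M$, the function $u$ vanishes to infinite order at $\tau=0$, and $v$ vanishes at $\tau=t$. Let $u'$ solve the second pair's problem with boundary value $f$. Define
$$\mathcal B(z,v)=\int_0^t\!\!\int_M\big(\langle dz,d\bar v\rangle_g+Vz\bar v-i\partial_\tau z\,\bar v\big)\,d\mathrm{vol}_g\,d\tau,$$
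and define $\mathcal B'$ in the same way for the second pair.

Integration by parts gives $\mathcal B(u'-u,v)=0$. Hence, by Green's formula,
$$(\mathcal B'-\mathcal B)(u',v)=\int_0^t\!\!\int_{\partial M}\bar v\,\big(\Lambda_{g',q'}f\,dS_{g'}-\Lambda_{g,q}f\,dS_g\big)\,d\tau=O(\varepsilon).$$
The last bound uses (7.2) and the trace theorem.

Apply (7.1) to $(i\partial_\tau-H')(u'-u)=(H'-H)u$. It gives
$$\|\partial_\tau(u'-u)\|_{L^2}+\|u'-u\|_{H^2}\lesssim d_1 .$$
So replacing $u'$ by $u$ in $(\mathcal B'-\mathcal B)(u',v)$ costs $O(d_1^2)$. Expanding the coefficients to first order, we find
$$\int_0^t\!\!\int_M\Big(-k(\nabla u,\nabla\bar v)+pu\bar v+\tfrac12\operatorname{tr}k\,\big[\langle du,d\bar v\rangle+Vu\bar v-i\partial_\tau u\,\bar v\big]\Big)\,d\mathrm{vol}_g\,d\tau=O(e).$$

At each point of $M$, the product $u\bar v$ vanishes at $\tau=0$ and at $\tau=t$. Therefore
$$\int_0^ti\partial_\tau u\,\bar v\,d\tau=\tfrac12\int_0^t(Hu\,\bar v+u\,H\bar v)\,d\tau .$$
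The square bracket can thus be replaced by $\frac12\Delta(u\bar v)$. The double integral is then exactly $D_tQ(w,w')$, which proves (7.3).

### 7.4. Conclusion

Apply Theorem 4 to $Q$. Put
$$F=1_Mk+LY,\qquad F_0=1_Mp+YV .$$
By (2.1), $\tilde A=-F$ and $\tilde W=F_0+\frac14\Delta\operatorname{tr}F$. Hence
$$\|F\|_{-\sigma}+\|F_0\|_{-\sigma-2}+\|\chi_0Y\|_{-\sigma}\lesssim e. \tag{7.4}$$

The field $Y$ is bounded in $H^1(N)$ and solves
$$L^*LY=-L^*(1_Mk)-PY .$$
This is a strongly elliptic transmission problem across $\partial M$. The field $Y$ has no jump. The jump of its conormal derivative, and the right sides in $M$ and in $O$, are bounded in $C^\infty$. By transmission regularity [Mc, Theorem 4.20], $Y$ is bounded in $H^r(M)$ and in $H^r(O)$ for every $r$. So are $F$ and $F_0$.

Fix $\gamma<1$ with $\gamma^2>\max(\theta,\frac12)$. Restrict (7.4) to $M$ and to $O$, and interpolate on each with these high-order bounds. We get
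$$\|F\|_{L^2(M)}+\|F_0\|_{L^2(M)}+\|LY\|_{C^1(\bar O)}+\|\chi_0Y\|_{C^1}\lesssim e^\gamma .$$
Integrate (2.3) along paths of bounded length in $\bar O$, starting from the ball where $\chi_0=1$. This gives $\|Y\|_{C^1(\bar O)}\lesssim e^\gamma$.

The two traces of $Y$ on $\partial M$ agree. So we can write $Y|_M=Y_0+Y_1$ with $Y_0\in H_0^1(M)$ and $\|Y_1\|_{H^1(M)}\lesssim e^\gamma$. Thus
$$\|k+LY_0\|_{L^2(M)}+\|p+Y_0V\|_{L^2(M)}\lesssim e^\gamma. \tag{7.5}$$

We now show that $\|Y_0\|_{H^1}\lesssim e^\gamma$.

*Case (a).* Since $\operatorname{div}k=0$, the tensors $k$ and $LY_0$ are orthogonal in $L^2(M)$. So $\|LY_0\|_{L^2}\lesssim e^\gamma$, and Korn's inequality applies.

*Case (b).* Here $k$ is a multiple of $g$. So the trace-free part $L^\circ Y_0$ of $LY_0$ is $O(e^\gamma)$ in $L^2$. Integration by parts gives
$$\|L^\circ Y_0\|_{L^2}^2=\int_M\Big(2|\nabla Y_0|^2+\big(2-\tfrac4n\big)(\operatorname{div}Y_0)^2-2\operatorname{Ric}(Y_0,Y_0)\Big).$$
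A conformal Killing field that vanishes on $\partial M$ is zero [DS]. By Rellich's theorem, $\|Y_0\|_{H^1}\lesssim\|L^\circ Y_0\|_{L^2}$ for $g_\infty$, and hence uniformly for large $j$.

In both cases (7.5) now gives $\|(k,p)\|_{L^2(M)}\lesssim e^\gamma$. We may assume $m\ge1$. Interpolating once more with the high-order bounds,
$$d_m\lesssim e^{\gamma^2}\lesssim\varepsilon^{\gamma^2}+d_m^{2\gamma^2}.$$
Since $2\gamma^2>1$ and $d_m\to0$, the last term is absorbed for large $j$. Thus $d_m\lesssim\varepsilon^{\gamma^2}\le\varepsilon^\theta$, which is the required contradiction. ∎

## 8. Proof of Theorem 3

Put $s_t(\lambda)=\sin(t\sqrt\lambda)/\sqrt\lambda$. The linearized wave data are
$$\mathcal W_tQ(w,w')=\int_0^tQ\big(s_\tau(H)w,\,s_{t-\tau}(H)w'\big)\,d\tau .$$
Define $\|\mathcal WQ\|_T$ in the same way as $\|DQ\|$, using $0\le t\le T$.

**The linear estimate.** We show that Theorem 4 holds with $\|\mathcal WQ\|_{T_0}$ on the right, for some $T_0$.

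Let $(\lambda_a,\phi_a)$ be the eigenpairs of $H$ on $N$. For a function $G$ with divided differences $G[\lambda,\lambda']$, set
$$\mathcal T_GQ(w,w')=\sum_{a,b}G[\lambda_a,\lambda_b]\,Q(\phi_a,\phi_b)\,(w,\phi_a)\overline{(w',\phi_b)}.$$
Direct integration gives $\mathcal W_t=-\mathcal T_{s_t}$, and $D_t=i\mathcal T_G$ for $G(\lambda)=e^{-it\lambda}$. Also
$$\mathcal T_GQ_Y(w,w')=([G(H),K_Y]w,w'),$$
which vanishes if $Y=0$ on $\omega$. So $Q$ and the perturbation $Q^\sharp$ of (6.2) have the same data of both kinds.

In Proposition 9 the data are used only in (4.1), where $G(\lambda)=e^{-2ihs_0\lambda}$. Up to negligible terms, the packets $w,w'$ there have spectrum in $h^{-2}I$, for a fixed compact interval $I\subset(0,\infty)$. Choose $\beta_1\in C_0^\infty(0,\infty)$ equal to $1$ near $I$. The sine transform gives, for $\lambda>0$,
$$G(\lambda)\beta_1(h^2\lambda)=\int_0^\infty\kappa(t)s_t(\lambda)\,dt,\qquad\kappa(t)=\frac2\pi\int_0^\infty\rho\,G(\rho^2)\beta_1(h^2\rho^2)\sin(t\rho)\,d\rho .$$
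We have $\kappa=O(h^{-2})$. By nonstationary phase, $\kappa(t)=O((h/t)^\infty)$ for $t\ge T_1$, with $T_1$ fixed.

Let $\tilde G=\int_0^{T_1}\kappa(t)s_t\,dt$. The derivative of $G-\tilde G$ is $O(h^\infty)$ on $h^{-2}I$, and it is $O(h^{-2})$ on $[\inf\operatorname{spec}H,\infty)$. Hence
$$\mathcal T_{G-\tilde G}Q^\sharp(w,w')=O(h^\infty)\|Q^\sharp\|_{-\ell-3},\qquad|\mathcal T_{\tilde G}Q^\sharp(w,w')|\lesssim h^{-10}\|\mathcal WQ\|_{T_1}.$$
This proves (4.1), and so Proposition 9, with $\|\mathcal WQ\|_{T_1}$ in place of $\|DQ\|$.

If no $T_0$ worked, we could run the argument of Section 6 along a sequence with $T_0\to\infty$. The limit would have zero wave data for all $t>0$. Its Laplace transform gives (5.1) for large negative $z$, and hence for all $z\notin\operatorname{spec}H$. The proof of Proposition 10 uses the data only through (5.1), so we reach the same contradiction.

**The nonlinear argument.** Suppose Theorem 3 fails. Choose counterexamples with $C=j$ and times $T_j\to\infty$. Extending boundary values in time shows that $\varepsilon_j(T)\le C_T\,\varepsilon_j(T_j)$ for each fixed $T$ and large $j$. So the limit pairs have equal maps for all times. They differ by a diffeomorphism fixing $\partial M$, by [BK, KKL].

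Carry out §7.2, and then fix $T=T_0$ from the linear estimate. Estimate (7.1) holds for the wave equation with $\partial_t^2z$ in place of $\partial_tz$, so (7.2) holds with the same proof.

In §7.3 take $u=s_\tau(H)w$ and $v=s_{t-\tau}(H)w'$, and replace $-i\partial_\tau$ by $\partial_\tau^2$ in $\mathcal B$. On $M$, two integrations by parts give
$$\int_0^t\partial_\tau^2u\,\bar v\,d\tau=-\tfrac12\int_0^t(Hu\,\bar v+u\,H\bar v)\,d\tau .$$
So the same $Q$ satisfies $\|\mathcal WQ\|_{T_0}\lesssim\varepsilon_j(T_0)+d_1^2$. Section 7.4 is unchanged. It gives $d_m\lesssim\varepsilon_j(T_0)^\theta\lesssim\varepsilon_j(T_j)^\theta$, a contradiction. ∎
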